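\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{changepage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\smin}{\operatorname{smin}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\bj}{\mathbf{j}}

\title{On Runge's theorem and the escaping set for quasiregular mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{adjustwidth}{1cm}{1cm}
\textbf{Abstract.} We prove a counterpart of the theorems of Runge and Arakelyan for quasiregular mappings in every dimension $d\geq 3$. A $K$-quasiregular mapping given near an Arakelyan set, and a local diffeomorphism near its boundary, agrees on that set with an entire quasiregular mapping whose dilatation is bounded in terms of $d$ and $K$ alone. We also construct a quasiregular mapping of $\R^d$ of transcendental type whose escaping set has Hausdorff dimension one. This answers a question of Bergweiler and Rempe: the sharp lower bound is $1$, and not $d-1$. Finally, we obtain slowly escaping and oscillating wandering domains of prescribed shape.
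\end{adjustwidth}

\section{Introduction}

The escaping set
\[
I(f)=\{x : f^n(x)\to\infty \text{ as } n\to\infty\}
\]
of a transcendental entire function $f$ was introduced by Eremenko \cite{Er}, who proved that it is non-empty and that its boundary is the Julia set. Rippon and Stallard \cite{RS} later showed that it always contains points which escape as slowly as we please.

In $\R^d$ the role of these functions is played by the quasiregular mappings of transcendental type, that is, those with an essential singularity at infinity. For such a mapping $f:\R^d\to\R^d$, Bergweiler, Fletcher, Langley and Meyer \cite{BFLM} proved that $I(f)$ has an unbounded component. Bergweiler and Nicks \cite{BN} defined the Julia set $J(f)$ as the set of points $x$ such that $\R^d\setminus\bigcup_{n\geq1} f^n(U)$ has capacity zero for every neighbourhood $U$ of $x$. Slow escape was established by Nicks \cite{Nicks}, and by Warren \cite{Warren} for mappings with poles.

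These theorems hold for all mappings in the class. In the plane they are complemented by a large supply of examples, which come from the approximation theorems of Runge and Arakelyan (see \cite{Gaier}) and from Bishop's quasiconformal folding \cite{Bishop}. No comparable tool has been available for $d\geq3$. Sums of quasiregular mappings need not be quasiregular, and transcendental examples have been built one at a time, as in \cite{BFN, DP, DS, NS1}. The extension and cobordism theorems in \cite{BE, PW} concern branched covers of compact manifolds. Our first result provides such a tool.

Let $\Omega\subset\R^d$ be a domain. A curve $\gamma:[0,\infty)\to\Omega$ is called proper if it eventually leaves each compact subset of $\Omega$. A relatively closed set $E\subsetneq\Omega$ is an \emph{Arakelyan set} if
\begin{enumerate}
\item[(A1)] every $x\in\Omega\setminus E$ is the initial point of a proper curve that avoids $E$, and
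\item[(A2)] for each compact $L\subset\Omega$ there is a compact $L'\subset\Omega$ such that, when $x\notin L'$, this curve can be chosen to avoid $L$ as well.
\end{enumerate}
In the plane these are the conditions in Arakelyan's theorem. For $\Omega=\R^d$ they hold for every compact set with connected complement, which is the setting of Runge's theorem.

\begin{thm}\label{Extension}
Let $d\geq3$ and $K\geq1$. There exists $K'=K'(d,K)$ with the following property. Let $E$ be an Arakelyan set in a domain $\Omega\subset\R^d$. Let $g$ be $K$-quasiregular in a neighbourhood of $E$, and a $C^1$ local diffeomorphism in a neighbourhood of $\Omega\cap\partial E$. Then there is a $K'$-quasiregular mapping $f:\Omega\to\R^d$ with $f=g$ on $E$. If $\Omega=\R^d$, then $f$ can be chosen to be of transcendental type.
\end{thm}

The conclusion is equality rather than approximation, and $K'$ does not depend on the geometry of $E$. The set $E$ cannot be allowed to have holes. Indeed, let $D$ be a component of $\Omega\setminus E$ with compact closure in $\Omega$, and let $g$ be a sense-preserving M\"obius map with its pole in $D$. Then every continuous extension of $g|_{\partial D}$ to a map $\overline{D}\to\R^d$ has degree $-1$ at $g(\infty)$, and so is not quasiregular. We do not know whether the smoothness assumption near $\partial E$ can be removed.

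\begin{cor}\label{Cor}
For $d\geq3$ there exists $K_d$ such that the following hold.
\begin{enumerate}
\item[\emph{(i)}] Arbitrary values on a closed discrete subset of a domain $\Omega\subset\R^d$ are taken by some non-constant $K_d$-quasiregular mapping $\Omega\to\R^d$. In particular, every domain carries a $K_d$-quasiregular mapping that has no quasiregular extension to a larger domain.
\item[\emph{(ii)}] If an open set $U\subset\R^d$ contains a curve tending to infinity, then some $K_d$-quasiregular mapping of transcendental type is the identity outside $U$, and another is bounded outside $U$.
\end{enumerate}
\end{cor}

The closest earlier result that we know of is due to Nicks and Sixsmith \cite{NS1}, who constructed a quasiregular mapping of $\R^3$ of transcendental type that is the identity in a half-space. Our proofs begin with a version of their mapping in all dimensions.

We next consider the size of the escaping set. Since $I(f)$ has an unbounded component, its Hausdorff dimension satisfies $\dim_H I(f)\geq1$. Rempe and Stallard \cite{ReS} showed that equality is possible in the plane. Bergweiler and Rempe \cite{BR} suggest that $\dim_H I(f)\geq d-1$ may hold for all quasiregular mappings of $\R^d$ of transcendental type, and they ask for the sharp lower bound. We show that it is $1$ in every dimension. In the statement, $BU(f)$ is the bungee set, which consists of the points whose orbit is unbounded but does not tend to infinity; see \cite{NS2, Warren}.

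\begin{thm}\label{Dimension}
For every $d\geq3$ there is a quasiregular mapping $f:\R^d\to\R^d$ of transcendental type such that
\[
\dim_H I(f)=\dim_H\bigl(I(f)\cup BU(f)\cup J(f)\bigr)=1.
\]
\end{thm}

Our last result illustrates the use of Theorem~\ref{Extension} in dynamics. Its planar models are due to Eremenko and Lyubich \cite{EL}, Boc Thaler \cite{BT}, and Mart\'i-Pete, Rempe and Waterman \cite{MRW}, and we follow their scheme.

\begin{thm}\label{Wandering}
Let $d\geq3$ and let $X\subset\R^d$ be a non-empty compact set with connected complement. There is a $K_d$-quasiregular mapping $f:\R^d\to\R^d$ of transcendental type such that $X\cap J(f)=\partial X$ and the sets $f^n(X)$ are pairwise disjoint and similar to $X$. Moreover, either one of the following can be arranged.
\begin{enumerate}
\item[\emph{(i)}] $f^n(X)\subset B(x_n,\epsilon_n)$ for all $n\geq1$, where the numbers $\epsilon_n>0$ and the distinct points $x_n\in\R^d\setminus X$ with $x_n\to\infty$ are given in advance.
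\item[\emph{(ii)}] $X\subset BU(f)$.
\end{enumerate}
\end{thm}

Each component of the interior of $X$ is therefore a wandering component of $\R^d\setminus J(f)$, and in case (i) it escapes at any prescribed rate.

Section~2 contains definitions and preliminary results. In Section~3 we interpolate between the identity and a Zorich map. Theorem~\ref{Extension} is proved in Section~4, by first extending $g$ with poles and then removing them. Sections~5 and~6 contain the proofs of Theorems~\ref{Dimension} and~\ref{Wandering}.

\section{Preliminary results}

\subsection{Quasiregular and quasimeromorphic mappings}

Throughout, $d\geq3$. Points of $\R^d=\R^{d-1}\times\R$ are written $x=(x',x_d)$ or $(y,t)$, and $e_1,\dots,e_d$ is the standard basis. For an invertible matrix $A$ with operator norm $\|A\|$, put
\[
\ell(A)=\|A^{-1}\|^{-1},\qquad H(A)=\|A\|/\ell(A).
\]
We write $GL^+$ for the matrices of positive determinant. Note that
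\begin{equation}\label{Perturb}
A\in GL^+,\ \|B-A\|\leq \tfrac12\ell(A)\quad\Longrightarrow\quad B\in GL^+,\ H(B)\leq3H(A).
\end{equation}

A continuous map $f\in W^1_{d,loc}(U)$ is $K$-quasiregular if $\|Df\|^d/K\leq \det Df\leq K\ell(Df)^d$ almost everywhere. It is quasiconformal if it is also injective. A map into $\R^d\cup\{\infty\}$ is $K$-quasimeromorphic if it is locally $K$-quasiregular after composition with a sense-preserving M\"obius map. In particular, a locally Lipschitz map with $Df\in GL^+$ and $H(Df)\leq H$ a.e.\ is $H^{d-1}$-quasiregular.

We use the following standard facts; see \cite{Rickman, Vaisala}. A non-constant $K$-quasiregular map of a domain is discrete and open, and satisfies $Df\in GL^+$ and $H(Df)\leq K$ a.e. Compositions of such maps are quasiregular and obey the chain rule a.e. A bounded quasiregular map of $\R^d$ is constant. The $K$-quasiconformal homeomorphisms of $\R^d$ fixing two given points form a compact family. Finally, two Sobolev maps that agree on a measurable set have the same derivative a.e.\ on that set.

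\subsection{Triangulations}

We need a well-known form of the Whitney decomposition.

\begin{lem}\label{Triangulation}
There exists $C=C(d)$ such that, for every open set $D\subset\R^d$ and continuous $\delta:D\to(0,\infty)$, there is a locally finite triangulation of $D$ with the following properties. Each $d$-simplex $S$ satisfies $\diam S\leq\min_S\delta$ and $(\diam S)^d\leq C\operatorname{vol}S$. At most $C$ of the $d$-simplices meet at any vertex, and their diameters differ by a factor at most $C$.
\end{lem}

\begin{proof}
By decreasing $\delta$, assume that it is $1$-Lipschitz and at most $\min\{1,\dist(\cdot,\partial D)\}$. Take the maximal dyadic cubes $Q\subset D$ with $4\diam Q\leq\min_Q\delta$. They tile $D$, and $\diam Q$ is comparable to $\delta$ on $Q$, so cubes that touch have comparable size. Consider those faces of these cubes, of all dimensions, that contain no smaller face of the same dimension. Triangulate them in order of increasing dimension by coning from their centres. Up to similarity, the simplices at a vertex form one of finitely many configurations depending only on $d$.
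\end{proof}

\subsection{Regular embeddings}

The following notion is needed only in Section~5. A smooth sense-preserving embedding $g$ of a domain $D\subsetneq\R^d$ into $\R^d$ is called \emph{$M$-regular} if
\[
H(Dg(x))\leq M\quad\text{and}\quad \dist(x,\partial D)\,\|D^2g(x)\|\leq M\,\ell(Dg(x))\quad\text{for } x\in D.
\]
This property is preserved by restriction to a subdomain and by composition with similarities.

\begin{lem}\label{Regular}
Let $g$ be $M$-regular on $D$, let $x\in D$ and put $\delta=\dist(x,\partial D)$. Then
\begin{equation}\label{Koebe}
\|Dg(z)-Dg(x)\|\leq\bigl(e^{2M|z-x|/\delta}-1\bigr)\ell(Dg(x))\quad\text{for } |z-x|\leq\delta/2.
\end{equation}
If $g_1$ is $M_1$-regular on $D_1\supset g(D)$, then $g_1\circ g$ is $11M^3M_1$-regular on $D$.
\end{lem}

\begin{proof}
Put $\ell_0=\ell(Dg(x))$. For $|z-x|\leq\delta/2$ we have
\[
\|D^2g(z)\|\leq(2M/\delta)\bigl(\ell_0+\|Dg(z)-Dg(x)\|\bigr),
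\]
so \eqref{Koebe} follows from Gr\"onwall's inequality. In particular $\|Dg-Dg(x)\|\leq\ell_0/2$ on $B(x,\delta/(5M))$. The image of this ball therefore contains $B(g(x),\ell_0\delta/(10M))$, and so $\dist(g(x),\partial D_1)\geq\ell_0\delta/(10M)$. The second claim now follows from $\|D^2(g_1\circ g)\|\leq\|D^2g_1\|\|Dg\|^2+\|Dg_1\|\|D^2g\|$.
\end{proof}

\section{Interpolation between the identity and a Zorich map}

For $0\leq x\leq1$ put $c(x)=2x-1$ and $s(x)=|c(x)|-1$. Extend these to functions of period $2$, with $c$ even and $s$ odd. Using the Lipschitz function
\[
\smin(b_1,\dots,b_{d-1})=\Bigl(\prod_k\sgn b_k\Bigr)\min_k|b_k|,
\]
define
\[
Z(x)=e^{x_d}\bigl(s(x_1),\dots,s(x_{d-1}),\smin(c(x_1),\dots,c(x_{d-1}))\bigr).
\]
This is a version of Zorich's analogue of the exponential function. For $j\in\mathbb{Z}^{d-1}$ it maps the open beam $\{\|x'-j\|_\infty<1/2\}$ homeomorphically onto one of the half-spaces $\{\pm z_d>0\}$, and it maps the boundary of the beam into $\{z_d=0\}$. In this beam, $z=Z(x)$ satisfies
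\begin{equation}\label{ZInverse}
e^{x_d}=\|z'\|_\infty+|z_d|,\qquad x_k=j_k\pm\tfrac12 e^{-x_d}z_k\quad(k<d),
\end{equation}
with signs depending only on $j$ and $k$. We write $\omega(x)=\max\{1,e^{x_d}\}$.

\begin{lem}\label{HalfSpace}
The map $Z$ is quasiregular. There exist $C_0=C_0(d)$ and a locally Lipschitz map $N=\id+P:\R^d\to\R^d$ such that $P(x)=0$ for $x_d\leq-1$, $P(x)=Z(x)$ for $x_d\geq C_0$, $|P|\leq C_0\omega$, and almost everywhere
\begin{equation}\label{NBounds}
DN\in GL^+,\qquad \omega/C_0\leq\ell(DN)\leq\|DN\|\leq C_0\omega.
\end{equation}
\end{lem}

\begin{proof}
We first define a planar map $(x,t)\mapsto(a,b)$. For $0\leq x\leq1$, set
\[
(a,b)=\begin{cases}
(x,\,t) & \text{if } t\leq-1,\\
(x,\,t+(1+t)x) & \text{if } -1\leq t\leq0,\\
(x+e^ts(x),\,e^tc(x)) & \text{if } t\geq1.
\end{cases}
\]
Cut the square $[0,1]^2$ into three triangles by joining $(0,0)$ to $(1,1)$ and to $(\frac12,1)$. On each triangle let $(a,b)$ be affine, with the vertex values that are already determined:
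\begin{gather*}
(0,0)\mapsto(0,0),\quad(1,0)\mapsto(1,1),\quad(1,1)\mapsto(1,e),\\
(\tfrac12,1)\mapsto(\tfrac12-e,0),\quad(0,1)\mapsto(0,-e).
\end{gather*}
The resulting map is continuous, with $a(0,t)=0$ and $a(1,t)=1$. Extend it to the plane so that, as functions of $x$, both $a-x$ and $b$ have period $2$, with $a-x$ odd and $b$ even.

Let $\Delta=a_xb_t-a_tb_x$. For $t<0$ we have $a_x=1$ and $\Delta\geq1$. Inside the three triangles, taken from right to left, $a_x$ equals $1$, $1+2e$, $1-2e$, the sign of $b$ is $+,+,-$, and $\Delta$ equals $e-1$, $2e^2-e$, $2e^2-e$. For $t>1$ we have $a_x=1+2e^t\sgn c$ and $\Delta=2e^{2t}+e^tc$. Thus, almost everywhere, the partial derivatives are $O(\omega)$, while $|a_x|/\omega$ and $\Delta/\omega^2$ are bounded below by a positive constant. Also,
\begin{equation}\label{Signs}
a_x>0\ \text{ for } t<0,\qquad a_xb>0\ \text{ for } t>0.
\end{equation}

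Now write $a_k=a(x_k,t)$ and $b_k=b(x_k,t)$, and define
\[
N_0(x',t)=(a_1,\dots,a_{d-1},\beta),\qquad
\beta=\begin{cases}\min_k b_k & \text{if } t\leq0,\\ \smin(b_1,\dots,b_{d-1}) & \text{if } t\geq0.\end{cases}
\]
The two formulas agree for $t=0$, since then all $b_k\geq0$. So $N_0$ is locally Lipschitz, and $\|DN_0\|=O(\omega)$. By \eqref{Signs}, at almost every point there is an index $i$ such that
\[
\nabla\beta=\Bigl(\prod_{k\neq i}\sgn a_x(x_k,t)\Bigr)\nabla b_i .
\]
For $k\neq i,d$, the only non-zero entry in the $k$th column of $DN_0$ is then the diagonal one. Hence
\[
\det DN_0=\Delta(x_i,t)\prod_{k\neq i}|a_x(x_k,t)|,
\]
which is at least a positive multiple of $\omega^d$. This gives \eqref{NBounds} for $N_0$. The same computation with $(a,b)=e^t(s,c)$ shows that $Z$ is quasiregular.

We have $N_0(x)=x$ for $x_d\leq-1$ and $N_0(x)=(x',0)+Z(x)$ for $x_d\geq1$. Let $\zeta$ be a $2$-Lipschitz function with $\zeta(t)=0$ for $t\leq t_0$ and $\zeta(t)=t$ for $t\geq2t_0$. If $t_0$ is large, then $N(x)=N_0(x)+\zeta(x_d)e_d$ has all the required properties.
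\end{proof}

The next lemma allows us to add the oscillating term $P$ to other mappings.

\begin{lem}\label{Modulation}
There exists $\epsilon_0=\epsilon_0(d)>0$ with the following property. Let $b,w:U\to\R^d$ and $A:U\to GL^+$ be locally Lipschitz on an open set $U\subset\R^d$. Suppose that almost everywhere $Dw\in GL^+$, $H(Dw)\leq H$, $H(A)\leq H$ and
\begin{enumerate}
\item[\emph{(M1)}] $\|A^{-1}Db\,(Dw)^{-1}-I\|\leq\epsilon_0\,\omega(w)$,
\item[\emph{(M2)}] $\|DA\|\leq\epsilon_0\,\ell(A)\,\ell(Dw)$.
\end{enumerate}
Then $F=b+A\,P(w)$ is quasiregular, with dilatation bounded in terms of $d$ and $H$.
\end{lem}

\begin{proof}
Since $\det Dw>0$ a.e., preimages of null sets under $w$ are null. So the chain rule applies, and gives
\[
DF=A\,DN(w)\,Dw+(Db-A\,Dw)+(DA)P(w).
\]
By (M1) and (M2), it follows that
\[
\|A^{-1}DF\,(Dw)^{-1}-DN(w)\|\leq\epsilon_0(1+C_0)\,\omega(w).
\]
Take $\epsilon_0=1/(2C_0(1+C_0))$ and apply \eqref{Perturb} and \eqref{NBounds}.
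\end{proof}

We shall use this lemma twice, in the same coordinates. Consider the nested half-cylinders
\begin{gather*}
Y=\{|y|<2,\ t>-3\},\qquad Y'=\{|y|\leq\tfrac32,\ t\geq-\tfrac52\},\\
Q=\{|y|\leq\tfrac12,\ t\geq-1\}.
\end{gather*}
Let $\Pi(y)=(2y,1-|y|^2)/(1+|y|^2)$ be inverse stereographic projection. For a large parameter $\lambda$, define on $Y$ the embedding
\begin{equation}\label{wDefn}
w(y,t)=\lambda\bigl(e^t\Pi(y)-e^{-2}e_d\bigr).
\end{equation}
Its image contains the half-space $\{x_d>0\}$. We have $Dw=\lambda e^tW(y)$, where $W:\R^{d-1}\to GL^+$ is smooth and independent of $\lambda$. The last coordinate of $w$ satisfies
\begin{equation}\label{wBounds}
w_d\geq\lambda e^t/5\ \text{ on } Q,\qquad w_d\leq-\lambda e^t/5\ \text{ on } Y\setminus Y'.
\end{equation}

\section{Proof of Theorem~\ref{Extension}}

\subsection{Extension with poles}

We first extend $g|_E$ to a quasimeromorphic mapping. For this we use Alexander's device \cite{Alexander} of mapping wrongly oriented simplices onto complements of simplices, which was applied to quasimeromorphic mappings in \cite{MS, Peltonen}. The dilatation is controlled by a general position argument of the kind used by Whitney \cite{Whitney}. In this subsection $C$ and $c$ denote positive constants depending only on $d$, and $\partial E$ is the boundary relative to $\Omega$.

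Let $D=\Omega\setminus E$. Multiplying $g$ by a smooth cut-off function, we obtain $G:\Omega\to\R^d$ which equals $g$ near $E$ and is $C^1$ near $D\cup\partial E$. Choose a positive continuous function $\nu\geq\|DG\|$ on $D\cup\partial E$, with equality near $\partial E$. Let $\eta\in(0,1)$ be a constant to be fixed below. Choose a positive continuous function $\delta<\dist(\cdot,\partial D)$ on $D$ such that
\[
\tfrac12\leq\nu(z)/\nu(x)\leq2\quad\text{and}\quad\|DG(z)-DG(x)\|\leq\eta\nu(x)\qquad\text{if } |z-x|\leq\delta(x).
\]
Triangulate $D$ by Lemma~\ref{Triangulation}. For a vertex $v$, let $r_v$ be $\eta\nu(v)$ times the largest diameter of a simplex containing $v$.

Enumerate the vertices, and choose points $F(v)\in B(G(v),r_v)$ one at a time, subject to the following rule. For each $d$-simplex $S$ containing $v$, the point $F(v)$ has distance at least $cr_v$ from the affine hull of the points already chosen for vertices of $S$. This is possible for small $c$, because there are at most $C$ such hulls and each lies in a hyperplane. Extend $F$ affinely to every simplex, and put $F=g$ on $E$.

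Let $x$ lie in a $d$-simplex $S$. At the vertices of $S$, the map $F$ differs from the first order Taylor polynomial of $G$ at $x$ by at most $C\eta\nu(x)\diam S$. Also, the volume of $F(S)$ is $1/d!$ times a product of $d$ heights, each at least $c\eta\nu(x)\diam S$. Therefore
\begin{equation}\label{Jiggle}
\|D(F|_S)-DG(x)\|\leq C\eta\nu(x),\qquad|\det D(F|_S)|\geq c(\eta\nu(x))^d.
\end{equation}
Hence $H(D(F|_S))\leq C\eta^{-d}$. Near $\partial E$ we have $\ell(DG)\geq\nu/K$. By \eqref{Perturb} and \eqref{Jiggle}, we can fix $\eta=\eta(d,K)$ so that $F$ is sense-preserving on every simplex that meets a certain neighbourhood of $E$. The simplices on which $F$ is sense-reversing then form a locally finite family in $\Omega$.

The difference $F-G$ vanishes on $E$. On $D$ it is bounded by $C\nu\delta$, and its derivative is bounded by $C\nu$. Thus $F$ is locally Lipschitz near $\partial E$, and $DF=Dg$ a.e.\ on $E$.

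Fix a regular simplex $S_0\subset B(0,1)$ centred at $0$, with Minkowski functional $p(x)\geq|x|$. Put
\[
q(x)=|x|+\chi(|x|)(p(x)-|x|),\qquad \mathcal{R}(x)=x/q(x)^2,
\]
where $\chi$ is smooth and non-decreasing, vanishes near $0$, and satisfies $\chi(|x|)=1$ near $\partial S_0$. Then $\mathcal{R}$ fixes $\partial S_0$ pointwise, and is a sense-reversing quasiconformal map of the interior of $S_0$ onto its exterior in $\R^d\cup\{\infty\}$. Suppose that $F$ agrees on a simplex $S$ with a sense-reversing affine map $F_S$. We then replace it on $S$ by $F_S\circ\alpha\circ\mathcal{R}\circ\alpha^{-1}$, where $\alpha$ is affine and $\alpha(S_0)=S$. This does not change $F$ on $\partial S$, and it creates one pole in $S$.

The new map $F$ is quasimeromorphic in $\Omega$ and equals $g$ on $E$. Its dilatation is bounded in terms of $d$ and $K$.

\subsection{Removing a pole}

The next lemma takes the place of Runge's method of moving poles.

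\begin{lem}\label{Pole}
Let $\gamma:[0,\infty)\to\Omega$ be a smooth proper embedding and let $U\subset\Omega$ be an open neighbourhood of its image. Suppose that $F$ is $K$-quasimeromorphic in $U$, and is a smooth local diffeomorphism into $\R^d$ on $U\setminus\{\gamma(0)\}$. Then there is a quasiregular map $U\to\R^d$, with dilatation bounded in terms of $d$ and $K$, that agrees with $F$ outside a subset of $U$ which is closed in $\Omega$.
\end{lem}

\begin{proof}
We begin by choosing coordinates. Parametrise $\gamma$ by arc length and prolong it to $[-s_0,\infty)$, for some small $s_0\in(0,1)$. Using a smooth orthonormal normal frame, define a sense-preserving map $\Psi(y,s)=\gamma(s)+\sum_iy_in_i(s)$. There is a positive continuous function $\delta$ such that, on $\{|y|\leq2\delta(s),\ s\geq-s_0\}$, the map $\Psi$ is an embedding into $U$ which is proper as a map into $\Omega$, $H(D\Psi)\leq2$, and
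\begin{equation}\label{Thin}
\delta(s)\|D^2(F\circ\Psi)\|\leq\ell(D(F\circ\Psi))\quad\text{when } s\geq1.
\end{equation}
Take a smooth positive function $\rho\leq\min\{\delta,s_0/3\}$ with $|\rho'|,|\rho''|\leq1$; a sum of bump functions with small coefficients will do. Let $s(t)$ solve $s'=\rho(s)$ with $s(0)=0$. It is defined for $t\geq-3$ and tends to infinity. Put
\[
\Theta(y,t)=\bigl(\rho(s(t))y,\,s(t)\bigr),\qquad\Phi=\Psi\circ\Theta,\qquad b_0=F\circ\Phi.
\]
On $\overline{Y}$, the quantities $\|D\Theta\|/\rho$, $\rho/\ell(D\Theta)$ and $\|D^2\Theta\|/\rho$ are bounded in terms of $d$. So $H(D\Phi)$ and $H(Db_0)$ are bounded in terms of $d$ and $K$, and
\begin{equation}\label{b0}
\|D^2b_0\|\leq C\ell(Db_0)\quad\text{on } Y\setminus B(0,\tfrac14).
\end{equation}
This follows from \eqref{Thin} where $s(t)\geq1$, and from compactness elsewhere. Here and below, $C$ may depend on $F$ and $\Phi$, but not on $\lambda$.

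Let $\psi:\R^{d-1}\to[0,1]$ be smooth, with $\psi=1$ for $|y|\leq\frac14$ and $\psi=0$ for $|y|\geq\frac12$. The map
\[
r(y,t)=\bigl(y,\ t-\psi(y)\max\{t+1,0\}\bigr)
\]
is the identity outside $Q$, sends $Y$ into $Y\setminus B(0,\frac14)$, and satisfies $\|Dr\|\leq Ce^t$. In particular, its image misses the pole. With $w$ as in \eqref{wDefn}, set
\[
b=b_0\circ r,\qquad A=(Db_0\circ r)(Dw)^{-1},\qquad\tilde F=b+A\,P(w).
\]

Both $H(A)$ and $H(Dw)$ are bounded in terms of $d$ and $K$. The matrix in (M1) is $Dw\,(Dr-I)(Dw)^{-1}$. It vanishes outside $Q$. On $Q$ its norm is at most $Ce^t$, whereas $\omega(w)\geq w_d\geq\lambda e^t/5$. Next, \eqref{b0} gives $\|DA\|\leq Ce^t\ell(A)$, whereas $\ell(Dw)\geq\lambda e^t/C$. Hence (M1) and (M2) hold for large $\lambda$.

By Lemma~\ref{Modulation}, the map $\tilde F:Y\to\R^d$ is quasiregular, with dilatation bounded in terms of $d$ and $K$. For large $\lambda$ we have $w_d\leq-1$ on $Y\setminus Y'$ by \eqref{wBounds}, and so $\tilde F=b_0$ there. It remains to replace $F$ by $\tilde F\circ\Phi^{-1}$ on $\Phi(Y')$.
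\end{proof}

\subsection{Completion of the proof}

Let $F$ be the map from Section~4.1. In $D$ it is a smooth local diffeomorphism outside a locally finite union $\Sigma$ of $(d-1)$-simplices, and also in a punctured neighbourhood of each pole. Outside a polyhedron of dimension $d-2$, the set $\Sigma$ is locally a hyperplane, and $DF$ extends continuously to it from each side with values in $GL^+$. We call such points of $\Sigma$ flat.

The poles do not accumulate in $\Omega$. By (A1) and (A2), they are the initial points of proper curves $\gamma_i$ that avoid $E$ and form a locally finite family in $\Omega$. Since $d\geq3$, by general position we may assume that the $\gamma_i$ are pairwise disjoint smooth embeddings. We may also assume that, apart from their initial points, they meet $\Sigma$ only transversally, in a closed discrete set of flat points.

We smooth $F$ near each such crossing point $z$. The one-sided derivatives $A_1,A_2$ at $z$ agree on a hyperplane. So their norms are comparable, and the determinant is an affine function on the segment $[A_1,A_2]$. Hence this segment lies in $GL^+$, and $H$ is bounded on it in terms of $d$ and $K$. Replace $F$ by $F+\chi(F_\epsilon-F)$, where $F_\epsilon$ is a mollification of $F$, and $\chi$ is a cut-off function equal to $1$ near $z$ and supported in a small ball. If first the ball and then $\epsilon$ are small enough, then the new derivative in the ball is as close to $[A_1,A_2]$ as we wish. We take these balls to be pairwise disjoint, contained in $D$, and locally finite in $\Omega$. The dilatation remains bounded in terms of $d$ and $K$.

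Now $F$ satisfies the hypotheses of Lemma~\ref{Pole} in neighbourhoods $U_i\subset D$ of the $\gamma_i$, which we may take to be pairwise disjoint and locally finite in $\Omega$. Applying the lemma in each $U_i$ gives the required map $f$.

If $\Omega=\R^d$, then we first add to $E$ a sequence of distinct points $z_n\to\infty$ of $\R^d\setminus E$, and put $g(x)=x-z_n$ near $z_n$. The enlarged set is still an Arakelyan set. The resulting map $f$ is non-constant, hence unbounded, and $f(z_n)=0$ for all $n$. So it is of transcendental type. This proves Theorem~\ref{Extension}.

\begin{proof}[Proof of Corollary~\ref{Cor}]
Let $K_d=K'(d,1)$. For (i), a closed discrete subset of $\Omega$ is an Arakelyan set, and we take $g$ to be a suitable translation near each of its points. If we prescribe zeros accumulating at every point of $\partial\Omega$, then $f$ cannot be extended, because non-constant quasiregular maps are discrete. For (ii), let $E$ be the complement of a thin open tube in $U$ around a smooth properly embedded ray. Take $g$ to be the identity, or a M\"obius map with its pole in the tube.
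\end{proof}

\section{Proof of Theorem~\ref{Dimension}}

We first build a mapping that is bounded outside a tube, where the tube narrows drastically at a sparse sequence of places. Points whose orbits soon pass one of these places lie very close to a family of curves. The difficulty comes from slow escaping points, because the preimages of a point are spread along the $(d-1)$-dimensional boundary of the tube. We deal with these by a quasiconformal change of variable which inserts an extra contraction by $2^{-m}$ at the $m$th pullback.

\subsection{A mapping that is bounded outside a narrowing tube}

Put $T_1=2$ and $T_{k+1}=T_k^3+2+\exp(d(T_k^3+1))$. Let $\kappa:\R\to[0,d]$ be smooth with $|\kappa'|\leq2d$, equal to $d$ on each interval $[T_k,T_k^3]$, and equal to $0$ outside the intervals $[T_k-1,T_k^3+1]$. Define
\[
\rho(t)=\exp\Bigl(-\int_0^t\kappa\Bigr),\qquad\Phi(y,t)=\Bigl(\rho(t)y,\ \int_0^t\rho\Bigr).
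\]
The integral of $\rho$ over $[T_k^3+1,T_{k+1}-1]$ is at least $1$. So $\Phi$ is a proper embedding of $\overline{Y}$ into $\R^d$, and it is the identity for $t\leq1$. We have
\[
D\Phi=\rho\,S(\kappa y),\qquad\text{where } S(z)=\begin{pmatrix}I&-z\\0&1\end{pmatrix}.
\]
The next lemma gives an analogue of the classical entire functions that are bounded outside a half-strip, which are also the starting point in \cite{ReS}.

\begin{lem}\label{Model}
There exist $R,\lambda>1$ and a quasiregular map $G_0:\R^d\to\R^d$ such that, with $w$ as in \eqref{wDefn} and $Y_+=\{w_d>2R\}\subset Y$, we have $G_0\circ\Phi=Z\circ w$ on $Y_+$, and $G_0$ is bounded outside $\Phi(Y_+)$.
\end{lem}

\begin{proof}
In this proof $C$ depends only on $d$. We choose first $R$ and then $\lambda$ large. Let $\iota(x)=(x',-x_d)/|x|^2$. Then $D\iota(x)=|x|^{-2}O(x)$, where $O(x)\in SO(d)$ depends smoothly on $x/|x|$.

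We work in $Y\setminus Q$, where $\frac12\leq|\Phi|\leq2+|t|$. Put
\[
b_0=\iota\circ\Phi,\qquad\mu=\log\bigl(\lambda e^t|\Phi|^2/\rho\bigr),\qquad\tilde w=w+\mu e_d.
\]
Then $|b_0|\leq2$, $|\nabla\mu|\leq C$ and $0\leq\mu\leq\log\lambda+Ce^t$. In particular, $\|Dw\,(D\tilde w)^{-1}-I\|\leq C/\lambda$. For $0\leq\tau\leq1$, set
\begin{align*}
\xi_\tau&=(1-\tau)\bigl(\Phi/|\Phi|+\tau(y,0)\bigr)-\tau e_d,\\
B_\tau&=O(\xi_\tau)\,S\bigl((1-\tau)\kappa y\bigr)\,W\bigl((1-\tau)y\bigr)^{-1}.
\end{align*}
We claim that $|\xi_\tau|\geq1/C$. For $\tau\leq\frac18$ or $\tau\geq\frac78$, the triangle inequality gives $|\xi_\tau|\geq\frac12$. For the remaining $\tau$, either $|y|>\frac12$ and then $|\xi_\tau'|\geq\tau(1-\tau)/2$, or $t<-1$ and then the last coordinate of $\xi_\tau$ is at most $-\tau$. This proves the claim. It follows that $B_\tau$, $B_\tau^{-1}$ and the first derivatives of $B_\tau$ with respect to $(\tau,y,t)$ are bounded by $C$. Moreover $Db_0\,(Dw)^{-1}=e^{-\mu}B_0$, and $B_1$ is a constant matrix.

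Let $\chi$ be $0$ on $(-\infty,R]$, be $1$ on $[2R,\infty)$, and be affine in between. By \eqref{wBounds}, the set $Y_0=\{w_d<3R\}\subset Y$ misses $Q$. On $Y_0$ define
\[
b=(1-\chi(w_d))\,b_0,\qquad A=e^{-\mu}B_{\chi(\tilde w_d)},\qquad F=b+A\,P(\tilde w).
\]
We apply Lemma~\ref{Modulation} with $\tilde w$ in place of $w$. Condition (M2) holds because
\[
\|DA\|\leq Ce^{-\mu}(1+\|D\tilde w\|/R)\leq C(1/\lambda+1/R)\,\ell(A)\,\ell(D\tilde w).
\]
Where $\tilde w_d<R$, we have $b=b_0$ and $A=Db_0\,(Dw)^{-1}$, so the left side of (M1) is at most $C/\lambda$. Where $\tilde w_d\geq R$, the left side of (M1) is at most $C$ if $w_d<R$, and at most $Ce^\mu$ if $w_d\geq R$. Since $\omega(\tilde w)=e^{w_d+\mu}$, it is at most $Ce^{-R}\omega(\tilde w)$ in both cases. So (M1) holds, and $F$ is quasiregular on $Y_0$. It is also bounded there, since $|F|\leq2+Ce^{-\mu}\omega(\tilde w)\leq2+Ce^{3R}$.

We may assume that $2R\geq C_0$. On $Y_0\cap Y_+$ we then have $F=e^{-\mu}B_1Z(w+\mu e_d)=B_1Z(w)$, and we extend $F$ to all of $Y_+$ by this last formula. On $Y\setminus Y'$, \eqref{wBounds} gives $\tilde w_d\leq-\lambda e^t/5+\log\lambda+Ce^t\leq-1$, so $F=b_0$ there. Finally, define $G_0=B_1^{-1}F\circ\Phi^{-1}$ on $\Phi(Y)$, and $G_0=B_1^{-1}\iota$ elsewhere.
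\end{proof}

We next describe the inverse branches of this map. For $r>0$ let
\[
\Gamma_r=\{x:|x'|<rx_d\},\qquad\Gamma_*=\Gamma_2-e_d\supset\overline{\Gamma_2}.
\]
Consider the cone $\mathcal{C}=\{z:z_d>0,\ z_1>|z_k|\text{ for } 1<k<d\}$. Its preimage under $Z$ is the disjoint union of the images of inverse branches $Z_j^{-1}$ defined on $\mathcal{C}$, where $j$ runs through an infinite subset of $\mathbb{Z}^{d-1}$. These branches are given by \eqref{ZInverse} with $e^{x_d}=z_1+z_d$. Choose a sense-preserving affine map $\alpha$ such that $\alpha(\Gamma_*)$ lies in $\mathcal{C}\cap\{z_1+z_d>e^{2R}\}$ and misses the bounded set $G_0(\R^d\setminus\Phi(Y_+))$. For a constant $t_*>1$ to be fixed later, put
\[
G(x)=\alpha^{-1}\bigl(G_0(x-t_*e_d)\bigr),\qquad L_j=t_*e_d+\Phi\circ w^{-1}\circ Z_j^{-1}\circ\alpha.
\]
Then $G^{-1}(\Gamma_*)$ is the disjoint union of the domains $V_j=L_j(\Gamma_*)$, and $G\circ L_j=\id$ on $\Gamma_*$.

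The maps $Z_j^{-1}$ on $\mathcal{C}$ differ by isometries. They, and the inverse of $e^t\Pi(y)$ on the upper half-space, turn dilations into translations. So they are regular, by compactness of the closed cross-sections. The map $\Phi$ is regular on $Y$, as $\kappa$ and $\kappa'$ are bounded. By Lemma~\ref{Regular}, there exists $M_1$, independent of $j$ and $t_*$, such that every $L_j$ is $M_1$-regular on $\Gamma_*$.

We call $t$ the \emph{height} of the point $t_*e_d+\Phi(y,t)$. Put
\[
t_j=\log(1+|j|),\qquad\beta_j=\rho(t_j)e^{-t_j}\leq1.
\]
For $x\in\Gamma_*$ we have $|Z_j^{-1}(\alpha(x))|\geq(1+|j|)/C$ and $\|D(Z_j^{-1}\circ\alpha)(x)\|\leq C/(1+|x|)$. At height $t$ we have $\|D(\Phi\circ w^{-1})\|\leq C\rho(t)e^{-t}$. Since $-d\leq\rho'/\rho\leq0$, we obtain
\begin{equation}\label{Branches}
\text{height of } L_j(x)\geq t_j-C,\qquad\|DL_j(x)\|\leq\frac{C\beta_j}{1+|x|},
\end{equation}
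with $C$ independent of $j$ and $x$.

\subsection{A correction lemma}

The distortion of long compositions of the $L_j$ need not be bounded. The following lemma lets us correct it after each step. It does for thin cones what the conformal trap method of Iwaniec and Martin \cite{IM} does for small balls. The essential point is that $M_0$ does not depend on $M$.

\begin{lem}\label{Correction}
There exists $M_0=M_0(d)\geq1$ such that for each $M$ there are $\theta\in(0,1)$ and $L\geq1$ with the following property. If $g$ is $M$-regular on $\Gamma_1$, then there is an $L$-bi-Lipschitz homeomorphism $u$ of $\R^d$, equal to the identity outside $\Gamma_1$, such that $g\circ u$ is $M_0$-regular on $\Gamma_\theta$.
\end{lem}

\begin{proof}
All bounds in this proof depend only on $d$ and $M$. The map $\mathcal{E}(y,t)=e^t(y,1)$ takes the cylinder $\{|y|<r\}$ onto $\Gamma_r$. By homogeneity, $\mathcal{E}$ on $\{|y|<1\}$ and $\mathcal{E}^{-1}$ on $\Gamma_1$ are regular, with a constant depending only on $d$. By Lemma~\ref{Regular}, $\tilde g=g\circ\mathcal{E}$ is regular on $\{|y|<1\}$ with a bounded constant.

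Let $\mathcal{T}$ be the group of lower triangular matrices with positive diagonal and last column $e_d$. It is a convex subset of $GL^+$. By the Gram--Schmidt process, for each $A\in GL^+$ there is a unique $B\in\mathcal{T}$ with $H(AB)=1$, and $B$ depends smoothly on $A$ and is unchanged when $A$ is multiplied by a positive scalar. Let $B(t)$ correspond to $A=D\tilde g(0,t)$. By regularity, $B$ has a bounded Lipschitz constant, and takes values in a compact convex set $\mathcal{K}\subset\mathcal{T}$ that contains $I$ and depends only on $d$ and $M$. Mollifying $B$ at a fixed small scale gives a smooth map $\tilde B:\R\to\mathcal{K}$ with bounded first and second derivatives, such that
\[
H\bigl(D\tilde g(0,t)\tilde B(t)\bigr)\leq\tfrac32\quad\text{for all } t.
\]

Given $\epsilon\in(0,\frac12)$, choose a smooth function $\chi:\R^{d-1}\to[0,1]$ that equals $1$ near $0$, vanishes for $|y|\geq\epsilon$, and satisfies $|y||\nabla\chi(y)|\leq\epsilon$. A slowly varying function of $\log|y|$ has these properties. Put
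\[
\tilde u(y,t)=(y,t)+\chi(y)\bigl(\tilde B(t)-I\bigr)(y,0).
\]
Since $\tilde Be_d=e_d$, the derivative $D\tilde u$ differs by $O(\epsilon)$ from $(1-\chi)I+\chi\tilde B\in\mathcal{K}$. Fix $\epsilon$ so small that \eqref{Perturb} applies. Then $\tilde u$ is a local diffeomorphism at bounded distance from the identity. It is therefore proper, and hence a diffeomorphism of $\R^d$. It is the identity for $|y|\geq\epsilon$, and $D\tilde u$, $(D\tilde u)^{-1}$ and $D^2\tilde u$ are bounded.

By Lemma~\ref{Regular}, $\tilde g\circ\tilde u$ is regular on $\{|y|<1\}$ with a bounded constant. On the axis its derivative is $D\tilde g(0,t)\tilde B(t)$. It follows from \eqref{Koebe} that $\tilde g\circ\tilde u$ is $2$-regular on $\{|y|<\theta\}$, provided $\theta=\theta(d,M)$ is small enough.

Let $u=\mathcal{E}\circ\tilde u\circ\mathcal{E}^{-1}$ on $\Gamma_1$, and $u=\id$ elsewhere. As $\tilde u$ changes $t$ by a bounded amount, $u$ is continuous at $0$, and $Du$ and $(Du)^{-1}$ are bounded. Finally, on $\Gamma_\theta$ the map $g\circ u$ is the composition of $\mathcal{E}^{-1}$ with a $2$-regular map, so Lemma~\ref{Regular} gives $M_0$.
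\end{proof}

\subsection{Construction of the mapping}

Apply Lemma~\ref{Correction} with $M=11M_1^3M_0$ to obtain $\theta$ and $L$. Then fix $t_*$ so large that $\{|x'|\leq2,\ x_d\geq t_*-3\}\subset\Gamma_\theta$. Thus $G$ is bounded outside $\Gamma_\theta$, and
\begin{equation}\label{Trap}
G^{-1}(\Gamma_*)=\bigcup_jV_j\subset\Gamma_\theta\subset\overline{\Gamma_2}\subset\Gamma_*.
\end{equation}
Define a bi-Lipschitz homeomorphism $\sigma$ of $\R^d$ by $\sigma(x)=2^{-\min\{1,\,2-|x'|/x_d\}}x$ on $\Gamma_2$, and $\sigma(x)=x$ elsewhere. On $\Gamma_1$ it is the similarity $x\mapsto x/2$.

For a word $\bj=(j_1,\dots,j_m)$, write $|\bj|=m$ and $L_\bj=L_{j_1}\circ\dots\circ L_{j_m}$. Let $\bj^-$ and $\bj'$ be the words obtained by deleting the last and the first letter respectively. The set $G^{-m}(\Gamma_*)$ is the disjoint union of the domains $L_\bj(\Gamma_*)$ with $|\bj|=m$.

We define $M_0$-regular embeddings $g_\bj$ of $\Gamma_\theta$ by induction, starting from $g_\varnothing=\id$. Let $|\bj|=m\geq1$. By Lemma~\ref{Regular}, the map $g_{\bj^-}\circ L_{j_m}\circ\sigma^m$ is $M$-regular on $\Gamma_1$. Let $u_\bj$ be the homeomorphism that Lemma~\ref{Correction} provides for it, and set
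\begin{equation}\label{gDefn}
U_\bj=\sigma^m\circ u_\bj,\qquad g_\bj=g_{\bj^-}\circ L_{j_m}\circ U_\bj\ \text{ on } \Gamma_\theta.
\end{equation}

Let $v_m=L_\bj\circ U_\bj\circ L_\bj^{-1}$ on each $L_\bj(\Gamma_*)$ with $|\bj|=m$, and let $v_m=\id$ elsewhere. This map is the identity outside the closed subset $G^{-m}(\overline{\Gamma_2})$ of $G^{-m}(\Gamma_*)$. It is therefore a quasiconformal homeomorphism of $\R^d$, with dilatation depending on $m$. Put $h_0=\id$ and $h_n=v_1\circ\dots\circ v_n$. By induction,
\begin{equation}\label{hFormula}
h_m\circ L_\bj=g_{\bj^-}\circ L_{j_m}\circ U_\bj\ \text{ on } \Gamma_*,\qquad\text{for } |\bj|=m\geq1.
\end{equation}
In particular $h_m\circ L_\bj=g_\bj$ on $\Gamma_\theta$. For $n\geq m$ we have $h_n=h_m$ outside $G^{-(m+1)}(\Gamma_*)$, and so also outside the larger set $G^{-m}(\Gamma_\theta)$.

\begin{lem}\label{Uniform}
The quasiregular maps $f_n=h_{n-1}\circ G\circ h_n^{-1}$ have dilatation bounded independently of $n$.
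\end{lem}

\begin{proof}
We partition $\R^d$ into countably many measurable sets, according to the position of $z=h_n^{-1}(x)$. It suffices to show that on each of them $f_n$ agrees with a map of uniformly bounded dilatation. Write $V=\bigcup_jV_j$ and $m=|\bj|$.

If $z\notin V$, then $f_n(x)=G(x)$.

If $z\in L_\bj(\Gamma_\theta\setminus V)$ with $1\leq m<n$, then $f_n=g_{\bj'}\circ g_\bj^{-1}$ at $x$. Both $g_{\b j'}$ and $g_\bj$ are $M_0$-regular.

In the remaining cases, either $z\in L_\bj(\Gamma_*\setminus\Gamma_\theta)$ with $1\leq m<n$, or $z\in L_\bj(\Gamma_*)$ with $m=n$. If $m=1$, then $f_n=u_\bj^{-1}\circ\sigma^{-1}\circ G$ at $x$. If $m\geq2$, then \eqref{hFormula} gives
\[
f_n=g_{(\bj')^-}\circ L_{j_m}\circ\bigl[\sigma^{m-1}\circ u_{\bj'}\circ u_\bj^{-1}\circ\sigma^{-m}\bigr]\circ L_{j_m}^{-1}\circ g_{\bj^-}^{-1}
\]
at $x$. All four maps inside the bracket preserve $\Gamma_1$. On $\Gamma_1$ the powers of $\sigma$ are similarities, while outside $\Gamma_1$ the bracket equals $\sigma^{-1}$. So the bracket has bounded dilatation, as do the other factors.
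\end{proof}

Let $\tilde h_n=L_j\circ h_{n-1}\circ L_j^{-1}$ on each $V_j$, and $\tilde h_n=\id$ elsewhere. As for $v_m$, this is a quasiconformal homeomorphism, and $G\circ\tilde h_n=h_{n-1}\circ G$. So $f_n=G\circ\phi_n$, where $\phi_n=\tilde h_n\circ h_n^{-1}$ is the identity outside $\Gamma_\theta$. By Lemma~\ref{Uniform} and the chain rule, the $\phi_n$ have uniformly bounded dilatation. A subsequence therefore converges to a quasiconformal homeomorphism $\phi$. We define
\[
f=G\circ\phi.
\]
This is a quasiregular mapping of transcendental type, since $G$ is.

The sets
\[
\Lambda_m=\bigcup_{|\bj|=m}g_\bj(\Gamma_\theta)
\]
satisfy $\Lambda_m=h_n(G^{-m}(\Gamma_\theta))$ for all $n\geq m$. By \eqref{Trap} we have $\overline{\Lambda_{m+1}}\subset\Lambda_m$. If $m\geq1$ and $x\notin\Lambda_m$, then $f_n(x)$ is the same point for all $n\geq m$, and this point is not in $\Lambda_{m-1}$. Hence $f(x)\notin\Lambda_{m-1}$. On the complement of $\Lambda_0=\Gamma_\theta$ we have $f=G$, which maps this complement into a bounded subset of itself. So every point outside $\Lambda=\bigcap_m\Lambda_m$ has a neighbourhood with bounded forward orbit. Consequently
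\begin{equation}\label{Inclusion}
I(f)\cup BU(f)\cup J(f)\subset\Lambda.
\end{equation}

\subsection{The dimension estimate}

Since $I(f)$ has an unbounded component \cite{BFLM}, it suffices by \eqref{Inclusion} to prove that $\dim_H\Lambda\leq1$. Fix $q\in(1,2]$. We write $\mathcal{H}(X)$ for the infimum of $\sum_i(\diam X_i)^q$ over all countable covers $(X_i)$ of $X$. From now on, $C$ may depend on $q$ and on the constants fixed above, but not on $k$, $m$ or $\bj$.

Each $u_\bj$ is $L$-bi-Lipschitz, fixes $0$ and preserves $\Gamma_1$. So \eqref{Branches} gives
\[
\|D(L_{j_m}\circ U_\bj)(x)\|\leq\frac{C\beta_{j_m}}{2^m+|x|}\quad\text{for } x\in\Gamma_\theta,\ |\bj|=m\geq1.
\]
By \eqref{gDefn}, it follows that
\begin{equation}\label{Contraction}
\|Dg_\bj(x)\|\leq\frac{C^m\,2^{-m(m-1)/2}\,\beta_{j_1}\cdots\beta_{j_m}}{1+|x|}.
\end{equation}

Fix $k$, and let $\mathcal{I}_k$ be the set of those $j$ for which $V_j$ contains a point of height at most $T_k^3$. For such $j$ we have $t_j\leq T_k^3+C$, by \eqref{Branches}. For an integer $i\geq0$, at most $Ce^{(d-1)i}$ indices satisfy $i\leq t_j<i+1$. Also, the choice of $\kappa$ gives $\rho(i)\leq Ce^{d(T_k-i)}$ for $0\leq i\leq T_k^3+C$. Hence
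\begin{equation}\label{Sum}
\sum_{j\in\mathcal{I}_k}\beta_j^q\leq\sum_{j\in\mathcal{I}_k}\beta_j\leq C\sum_{i=0}^\infty e^{(d-2)i}e^{d(T_k-i)}\leq Ce^{dT_k}.
\end{equation}
The points of height at most $T_k^3$ lie in a bounded convex set $D_k\subset\Gamma_\theta$. Those of greater height lie in the half-cylinder
\[
A_k=\{|x'|\leq\delta_k,\ x_d\geq t_*\}\subset\Gamma_\theta,\qquad\text{where } \delta_k=2e^{-d(T_k^3-T_k)}.
\]

Let $x\in\Lambda$. There is a sequence $(j_1,j_2,\dots)$ such that, for every $m\geq0$, we have $x=g_{(j_1,\dots,j_m)}(z_m)$ with $z_m\in V_{j_{m+1}}$. If $z_m\notin A_k$, then $z_m\in D_k$ and $j_{m+1}\in\mathcal{I}_k$. By considering the first $m$, if any, for which $z_m\in A_k$, we see that $\Lambda\subset A_k\cup\Lambda'_k\cup\Lambda''_k$, where
\[
\Lambda'_k=\bigcup_{m\geq1}\ \bigcup_{\bj\in\mathcal{I}_k^m}g_\bj(A_k),\qquad
\Lambda''_k=\bigcap_{m\geq1}\ \bigcup_{\bj\in\mathcal{I}_k^m}g_\bj(D_k).
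\]

By \eqref{Contraction} and \eqref{Sum}, for every $m$ we have
\[
\mathcal{H}(\Lambda''_k)\leq(\diam D_k)^q\bigl(Ce^{dT_k}\bigr)^m2^{-m(m-1)/2}.
\]
Letting $m\to\infty$ gives $\mathcal{H}(\Lambda''_k)=0$.

Next, cut $A_k$ into cylinders of length $\delta_k$, numbered by $i\geq0$. The $i$th cylinder has diameter at most $3\delta_k$, and $|x|\geq i\delta_k$ on it. We have $\sum_i(3\delta_k/(1+i\delta_k))^q\leq C\delta_k^{q-1}$. So \eqref{Contraction} and \eqref{Sum} yield
\[
\mathcal{H}(\Lambda'_k)\leq C\delta_k^{q-1}\sum_{m\geq1}\bigl(Ce^{dT_k}\bigr)^m2^{-m(m-1)/2}\leq\delta_k^{q-1}e^{CT_k^2}.
\]

Finally, $\mathcal{H}(A_k\cap B(0,r))\leq Cr\delta_k^{q-1}$ for each $r\geq1$. Altogether,
\[
\mathcal{H}(\Lambda\cap B(0,r))\leq Cr\exp\bigl(CT_k^2-d(q-1)(T_k^3-T_k)\bigr),
\]
and the right side tends to $0$ as $k\to\infty$. So $\Lambda$ has zero $q$-dimensional Hausdorff measure for every $q>1$. This proves Theorem~\ref{Dimension}.

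\section{Proof of Theorem~\ref{Wandering}}

All similarities below are sense-preserving. Choose pairwise disjoint closed balls $Q_1,Q_2,\dots$ in $\{x:0<\dist(x,X)<1\}$, with radii tending to $0$, whose set of accumulation points is exactly $\partial X$. In case (i), choose them to miss the points $x_n$. The sets
\[
X_n=X\cup\bigcup_{i>n}Q_i,\qquad n\geq0,
\]
are compact and have connected complements.

For (i), take closed balls $B_n\subset B(x_n,\min\{1,\epsilon_n\})$, $n\geq1$, that are disjoint from each other and from $X_0$. Let $S_0=\id$, and for $n\geq1$ let $S_n$ be a similarity mapping $X_0$ into the interior of $B_n$. Put
\[
E=X_0\cup\bigcup_{n\geq1}S_n(X_n\cup Q_n).
\]
This is an Arakelyan set. Indeed, a point of $B_n\setminus E$ can be joined to $\partial B_n$ within $B_n\setminus E$, and a curve to infinity in $\R^d\setminus X_0$ can be diverted along the boundaries of the balls $B_n$, which have bounded radii. For $n\geq0$, define $g=S_{n+1}\circ S_n^{-1}$ near $S_n(X_n)$. For $n\geq1$, let $g$ near $S_n(Q_n)$ be a similarity that maps this ball onto $\overline{B(0,n)}$. Let $f$ be the mapping of transcendental type given by Theorem~\ref{Extension}.

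Then $f^n=S_n$ on $X_{n-1}$. So the sets $f^n(X)$ are pairwise disjoint and similar to $X$, and (i) holds. The forward orbit of $X$ omits a ball, so the interior of $X$ does not meet $J(f)$. On the other hand, any neighbourhood of a point of $\partial X$ contains infinitely many $Q_n$, and $f^{n+1}(Q_n)\supset B(0,n)$. The forward orbit of such a neighbourhood is all of $\R^d$, and therefore $\partial X\subset J(f)$.

For (ii), translate so that $X\subset\{x_1<-10\}$. Put $c_n=4ne_1$, and let
\[
D_n=\overline{B(c_n,1)}\quad(n\geq0),\qquad B_n=\overline{B(c_n+3e_2,1/2)}\quad(n\geq1).
\]
Define $S_n$ and $E$ as before, and add all the balls $D_n$ to $E$. This again gives an Arakelyan set. Near $D_n$ put $g(x)=c_{n+1}+4(x-c_n)$, so that $g(D_n)\supset D_{n+1}\cup B_{n+1}$. Composing the inverses of the first $n$ of these maps gives a similarity $\tau_n$ with $\tau_n(B_n)\subset D_0$ and $g^n\circ\tau_n=\id$ on $B_n$. Near $S_n(X_n)$ we now put $g=\tau_{n+1}\circ S_{n+1}\circ S_n^{-1}$, and near $S_n(Q_n)$ we keep the earlier definition. Let $f$ be given by Theorem~\ref{Extension}.

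The successive images of $X$ under $f$ lie in
\[
D_0,\ B_1,\quad D_0,\ D_1,\ B_2,\quad D_0,\ D_1,\ D_2,\ B_3,\quad\dots,
\]
and so $X\subset BU(f)$. These images are pairwise disjoint, because each $B_n$ is visited exactly once. Each $Q_n$ is mapped onto $\overline{B(0,n)}$ by some iterate of $f$, so $X\cap J(f)=\partial X$ as before. This proves Theorem~\ref{Wandering}.

\end{document}
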